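\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}

\title[The motivic section problem over finite fields]{The motivic section problem for affine varieties over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a motivic form of the section conjecture for affine varieties over a finite field. A lift of Frobenius to the \'etale fundamental group comes from a rational point if and only if its characteristic polynomial on every abelian scheme is a Weil polynomial independent of $\ell$. We give a similar characterization of the Frobenius elements in the absolute Galois group of a global field. The proofs combine independence of $\ell$ with a rigidity theorem for Kummer covers of the line branched at four points.
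\end{abstract}
\maketitle

\section{Introduction}

Grothendieck's 1983 letter to Faltings \cite{Gro} proposes that the rational points of a projective hyperbolic curve $X$ over a number field $K$ are exactly the conjugacy classes of sections of $\pi_1(X)\to\Gal_K$. A section coming from a point has a further property that group theory does not display: it carries the $\ell$-adic realizations of a family of motives on $X$ to the realizations of a single motive, the fiber. The \emph{motivic section problem} asks whether this property forces a section to come from a point. Over number fields, Esnault--Levine \cite[Introduction]{EL} ask for a condition separating out the geometric sections of the mixed Tate fundamental group. Betts and Dan-Cohen \cite{BD} study augmentations of motivic cochain algebras, which they expect to be far more numerous than points.

Over a finite field the gap between sections and points is especially wide. The Galois group is free, so every lift of Frobenius to $\pi_1(X)$ defines a section, even if $X$ has no rational point; see \cite[Chapter 15]{Stix}. For curves, Tamagawa \cite[\S\S2--3]{Tam} recognizes the geometric sections by the existence of a rational point on every compactified cover to which the section lifts. This is a positivity condition on Lefschetz numbers. Positivity also characterizes point counts among motivic measures, by Ellenberg--Larsen \cite{EllLar}. The properties of a motive over a finite field, namely integrality, independence of $\ell$ and the Riemann hypothesis, include no such positivity. We show that they nevertheless determine the rational points of every affine variety, in any dimension. We know of no earlier result of this kind, even for the affine line.

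We fix some notation. Let $q$ be a power of a prime $p$, and let $\ell$ always denote a prime different from $p$. Frobenius elements are arithmetic. A \emph{$q$-Weil polynomial} is a monic polynomial with integer coefficients whose complex roots have absolute value $\sqrt q$. We write $V_\ell A$ for the rational Tate module of an abelian scheme $A$.

\begin{thm}\label{thm:affine}
Let $X$ be a geometrically connected affine scheme of finite type over $\FF_q$, and let $\sigma\in\pi_1(X)$ lift the Frobenius of $\Gal_{\FF_q}$. Suppose that for every abelian scheme $A\to X$, the characteristic polynomial of $\sigma$ on $V_\ell A$ is a $q$-Weil polynomial independent of $\ell$. Then $\sigma$ is a Frobenius element at a unique point of $X(\FF_q)$.
\end{thm}

The converse is Weil's theorem. Call a section $s\colon\Gal_{\FF_q}\to\pi_1(X)$ \emph{motivic} if for every abelian scheme $A\to X$ there is an abelian variety $A_0/\FF_q$ with $s^*V_\ell A\cong V_\ell A_0$ for all $\ell$. We obtain at once:

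\begin{cor}
For $X$ as above, $X(\FF_q)$ maps bijectively onto the set of conjugacy classes of motivic sections.
\end{cor}

The method also applies to global fields. In particular, it identifies the Frobenius elements of $\Gal(\ol\QQ/\QQ)$ from their action on abelian varieties over $\QQ$.

\begin{thm}\label{thm:global}
Let $K$ be a global field of characteristic $0$ or $p$, with separable closure $K^s$. For $\sigma\in\Gal_K$, the following are equivalent.
\begin{enumerate}
\item The element $\sigma$ fixes a place of $K^s$ of residue characteristic $p$ and acts on its residue field by $x\mapsto x^q$.
\item For every abelian variety $A/K$, the characteristic polynomial of $\sigma$ on $V_\ell A$ has integer coefficients, is independent of $\ell$, and has complex roots of absolute value at most $q$. It is a $q$-Weil polynomial if $A$ has potentially good reduction at all places of residue characteristic $p$.
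\end{enumerate}
\end{thm}

\begin{rmk}
Theorem \ref{thm:affine} fails for general projective varieties. The Fermat quartic surface over $\FF_5$ is geometrically simply connected and has no rational point. Its unique lift of Frobenius satisfies the hypothesis, since all its sufficiently high powers come from points over extension fields. Our proof uses wildly ramified covers of $X$, and we do not settle the problem for projective hyperbolic curves or for tame fundamental groups. Nor do we address the questions over number fields cited above.
\end{rmk}

\subsection{Strategy of proof and overview}
As usual in anabelian geometry, Kummer theory attaches to $\sigma$ a multiplicative ``evaluation'' $e$ on units, and the difficulty is additivity. We study $e(\lambda)$ and $e(\lambda-1)$ through a line $P\subset\PP^3$ meeting the coordinate planes in four points of cross-ratio $\lambda$. The traces of $\sigma$ on the cohomology of Kummer sheaves on $P$, that is, on the hypergeometric local systems of rank two, are the Fourier coefficients of a function on $(\FF_q^\times)^3$. For a true Frobenius element this is the indicator function of a line. In general, independence of $\ell$ makes the function integer-valued, and the Weil bound makes it sparse. An incidence relation then shows that it is essentially a signed sum of boundedly many lines. Finally, the sharp constant in the Weil bound leaves only a single line or its degeneration into two.

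In \S\ref{s:background} we construct these functions. In \S\ref{s:rigidity} we prove the rigidity statement, Theorem \ref{thm:rigidity}. In \S\ref{s:proofs} we deduce the main theorems.

\section{Background on traces and Kummer sheaves}\label{s:background}

\subsection{Passing to finite covers}
The hypotheses of the main theorems propagate to covers by Weil restriction.

\begin{lem}\label{lem:covers}
Let $Y$ be $X$ or $\Spec K$ as above. Suppose $\gamma\in\pi_1(Y)$ acts on the roots of unity of order prime to $p$ by $\zeta\mapsto\zeta^Q$, where $Q>1$ is a power of $p$. Suppose that $\tr(\gamma\mid V_\ell A)$ is rational and independent of $\ell$ for every abelian scheme $A\to Y$.

Let $Y'\to Y$ correspond to an open subgroup $H$ containing $\gamma$, and let $A'\to Y'$ be a projective abelian scheme. Then $\tr(\gamma\mid V_\ell A')$ is rational and independent of $\ell$, and every eigenvalue of $\gamma$ on $V_\ell A'$ occurs on $V_\ell\Res_{Y'/Y}A'$.
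\end{lem}

\begin{proof}
The Tate module of a Weil restriction is the induced representation, which gives the last assertion. Let $\gamma_1=\gamma,\gamma_2,\dots,\gamma_r$ be those elements $g^{-1}\gamma g$ that lie in $H$, as $g$ runs through representatives of $\pi_1(Y)/H$.

There is a finite quotient of $H$ in which $\gamma_i$ and $\gamma$ generate conjugate subgroups only when $\gamma_i$ is $H$-conjugate to $\gamma$. Indeed, if they generate conjugate subgroups in every finite quotient, then by compactness $\gamma_i$ is $H$-conjugate to $\gamma^a$ for some $a\in\wh\ZZ$. The action on roots of unity forces $a=1$, because $Q$ has order $m$ modulo $Q^m-1$.

On this quotient, let $\theta$ be the indicator function of the elements that generate a conjugate of $\langle\gamma\rangle$. By Artin's theorem \cite[\S13.1]{Serre}, $\theta$ is a rational linear combination of permutation characters. If $\psi$ is the permutation character of a finite \'etale cover $Y''\to Y'$, then
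\[
\sum_i\psi(\gamma_i)\tr(\gamma_i\mid V_\ell A')=\tr(\gamma\mid V_\ell\Res_{Y''/Y}A'_{Y''}).
\]
Hence the left side remains rational and independent of $\ell$ when $\psi$ is replaced by $\theta$. It then becomes a fixed positive integer times $\tr(\gamma\mid V_\ell A')$.
\end{proof}

\subsection{Counting functions}\label{ss:counting}
For the rest of this section and throughout \S\ref{s:rigidity}, we fix the following.
\begin{itemize}
\item $N=q-1$, and $F$ is a global field of characteristic $0$ or $p$ containing the group $M$ of $N$-th roots of unity.
\item $\sigma\in\Gal_F$ acts on all roots of unity of order prime to $p$ by $\zeta\mapsto\zeta^q$.
\item $e\colon F^\times\to M$ is the homomorphism $e(x)=\sigma(y)/y$, where $y^N=x$. It is the identity on $M$.
\end{itemize}
We also choose a prime $\ell$ and identify $\ol\QQ_\ell$ with $\mathbb C$. Cohomology is always geometric.

Let $\TT$ be a split torus over $F$ and put $T=\TT[N]$, so that $e$ induces a map $\TT(F)\to T$. Write $[N]_*\ol\QQ_\ell=\bigoplus_\chi\mathcal L_\chi$, where $\chi$ runs through the characters of $T$ and $\sigma^{-1}$ acts on the stalk of $\mathcal L_\chi$ at $x\in\TT(F)$ by $\chi(e(x))$. For a function $f$ on $T$, put $\wh f(\chi)=\sum_{g\in T}f(g)\chi(g)$. Norms of functions on $T$ refer to counting measure.

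For an $F$-variety $Z$ with a morphism $u\colon Z\to\TT$, define $m_Z\colon T\to\mathbb C$ by
\[
\wh m_Z(\chi)=\sum_i(-1)^i\tr\bigl(\sigma^{-1}\mid H^i_c(Z,u^*\mathcal L_\chi)\bigr).
\]
Point counts attached to an arbitrary Galois element also appear in the model theory of pseudofinite fields; see \cite{Joh}. Excision, the K\"unneth formula and the functoriality of Kummer sheaves give the following rules.
\begin{itemize}
\item The function $m_Z$ is additive for a decomposition into an open subvariety and its complement, and $m_{Z\times Z'}(g,g')=m_Z(g)m_{Z'}(g')$.
\item Composing $u$ with a homomorphism of tori pushes $m_Z$ forward by summation over fibers. Translating $u$ by $x\in\TT(F)$ translates $m_Z$ by $e(x)$.
\item A point $x\in\TT(F)$ has function $\delta_{e(x)}$, and $m_\TT=1$. Over the trivial torus, $m_{\PP^1}=q+1$.
\end{itemize}

Now let $\TT\subset\PP^r$ be the standard torus. For $Z\subset\PP^r$ we put $Z^\circ=Z\cap\TT$ and $m_Z=m_{Z^\circ}$. Call a line $P\subset\PP^r$ \emph{transverse} if it meets the coordinate hyperplanes in $r+1$ distinct points. Its inverse image $C_P$ under the coordinatewise $N$-th power map is a smooth, projective, geometrically connected curve with an action of $T$.

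\begin{lem}\label{lem:integral}
Let $P\subset\PP^r_F$ be a transverse line.
\begin{enumerate}
\item If $\tr(\sigma\mid V_\ell\Jac C_{gP})$ is an integer independent of $\ell$ for every $g\in T$, then $m_P$ is integer-valued.
\item If $r=3$ and $\chi\ne1$, then $-\wh m_P(\chi)$ is a sum of two numbers. Each is either a root of unity or an eigenvalue of $\sigma^{-1}$ on the isotypic part of $H^1(C_P,\ol\QQ_\ell)$ corresponding to $\mathcal L_\chi$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $C=C_{g^{-1}P}$. By Fourier inversion, $|T|m_P(g)$ is the alternating trace of $\sigma^{-1}$ on $H^*_c(C^\circ,\QQ_\ell)$. This equals
\[
1+q-\tr(\sigma\mid V_\ell\Jac C)-\#\{\text{points of $C\setminus C^\circ$ fixed by $\sigma$}\},
\]
an integer independent of $\ell$. At almost every place of $F$, the alternating trace of geometric Frobenius counts the rational points of the reduction of $C^\circ$, on which $T$ acts freely. By Chebotarev's theorem and continuity, the alternating trace of every element of $\Gal_F$ therefore lies in $|T|\ZZ_\ell$. This holds for all $\ell\ne p$, and $p\nmid|T|$. So $m_P(g)\in\ZZ$.

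(2) The sheaf $\mathcal L_\chi$ is tame and geometrically nontrivial on $P^\circ$, a line with four points removed. Its compactly supported cohomology is thus two-dimensional and lies in degree one. The kernel of $H^1_c(C_P^\circ)\to H^1(C_P)$ is a quotient of a permutation representation, and the claim follows.
\end{proof}

\subsection{A field with $q$ elements}
Let $\Lambda\subset\Gm^2$ be the line $x+y=1$. The next lemma recovers addition from the analogues of Jacobi sums for $\sigma$. A closely related reconstruction is due to Snowden \cite{Sno}.

\begin{lem}\label{lem:field}
Suppose that $m_\Lambda$ is integer-valued. Then $k=M\cup\{0\}$ has a field structure, with multiplicative group $M$ and $e(-1)=-1$, satisfying the following. If $Z$ is a hyperplane $\sum v_ix_i=0$ in $\PP^2$ or $\PP^3$ with at least three nonzero coefficients, then $m_Z$ is the indicator function of $\sum e(v_i)x_i=0$. Here $e(0)=0$.
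\end{lem}

\begin{proof}
We have $\wh m_\Lambda(1)=N-1$. For the $3(N-1)$ characters $\chi=(\chi_1,\chi_2)$ with exactly one of $\chi_1,\chi_2,\chi_1\chi_2$ trivial, $\wh m_\Lambda(\chi)$ is a root of unity. For the remaining $(N-1)(N-2)$ characters, Poincar\'e duality gives $\wh m_\Lambda(\chi)\wh m_\Lambda(\chi^{-1})=q$. Hence
\[
N^2\sum_g m_\Lambda(g)^2=(N-1)^2+3(N-1)+(N-1)(N-2)(N+1)=N^2(N-1).
\]
Thus $\sum m_\Lambda^2=\sum m_\Lambda$, and $m_\Lambda$ takes only the values $0$ and $1$.

Put $\epsilon=e(-1)$. The function $x/y$ identifies $\Lambda$ with $\Gm\setminus\{-1\}$, so it pushes $m_\Lambda$ forward to $1-\delta_\epsilon$. For $a,b\in M$ with $b\ne\epsilon a$, there is therefore a unique $c\in M$ with $m_\Lambda(a/c,b/c)=1$. Set $a\oplus b=c$ and $a\oplus\epsilon a=0$, and let $0$ be neutral. This operation is commutative, and multiplication distributes over it.

Let $\Pi\subset\Gm^3$ be the plane $x+y+z=1$. Its open subset $x+y\ne0$ is the isomorphic image of $\Lambda\times\Lambda$ under $((u,z),(x,y))\mapsto(ux,uy,z)$. The complement is $\{(x,-x,1)\}$. By the rules of \S\ref{ss:counting}, $m_\Pi$ is the indicator function of $(a\oplus b)\oplus c=1$. Since $m_\Pi$ is symmetric in its three variables, scaling shows that $\oplus$ is associative. So $k$ is a field. Finally, for each hyperplane in the statement, $Z^\circ$ is a translate of $\Lambda$, $\Pi$ or $\Lambda\times\Gm$, up to permuting coordinates.
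\end{proof}

From now on we write $+$ for $\oplus$, and sums of values of $e$ are always taken in $k$. The field $k$ does not change when $F$ is replaced by a finite extension fixed by $\sigma$. If $F$ has characteristic $p$, the Grothendieck trace formula shows that the hypothesis of Lemma \ref{lem:field} holds and that $k$ is $\FF_q\subset F$ with its usual addition.

\section{Rigidity for lines in $\PP^3$}\label{s:rigidity}

Assume that $m_\Lambda$ is integer-valued, and regard $T=(k^\times)^4/k^\times$ as a subset of $\PP^3(k)$. Let $S_i\subset T$ be the subgroup that scales the $i$-th coordinate, and let $S_{ij}$ be the subgroup that scales the $i$-th and $j$-th coordinates by a common factor. These are seven subgroups, each of order $N$. Call a character of $T$ \emph{degenerate} if it is trivial on one of them. For $\lambda\in F\setminus\{0,1\}$, consider the transverse line
\[
P_\lambda=\{(u:v:u+v:u+\lambda v)\}\subset\PP^3.
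\]

\begin{thm}\label{thm:rigidity}
There is an absolute constant $q_0$ such that the following holds for $q\ge q_0$. Suppose that $f=m_{P_\lambda}$ is integer-valued, that $|\wh f(\chi)|\le2q$ for all $\chi$, and that $|\wh f(\chi)|\le2\sqrt q$ for all nondegenerate $\chi$. Then either the three elements
\[
e(\lambda-1),\qquad 1,\qquad -e(\lambda)
\]
of $k$ have sum zero, or two of them do. If $|\wh f(\chi)|\le2\sqrt q$ for all $\chi\ne1$, then the three have sum zero.
\end{thm}

In the rest of this section we assume these hypotheses and write $P=P_\lambda$. All implied constants are absolute, and $q$ is sufficiently large. There are at most $7N^2$ degenerate characters, so Parseval's identity and integrality give
\begin{equation}\label{eq:sparse}
\|f\|_1\le\|f\|_2^2=O(q).
\end{equation}

\subsection{An incidence relation}
Write $x\perp h$ if $\sum x_ih_i=0$, and write $L^\perp$ for the line orthogonal to a line $L$. Put $f'=m_{P^\perp}$.

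\begin{lem}\label{lem:incidence}
The function $f'$ is a translate of $f$. For every $h\in T$,
\[
\Bigl|\,qf'(h)-\sum_{x\perp h}f(x)\Bigr|\le3,
\]
and the same holds with $f$ and $f'$ exchanged.
\end{lem}

\begin{proof}
The coordinates of $P$ are four pairwise independent linear forms $u_i$ on $F^2$. The forms $u_i\otimes u_i$ lie in the three-dimensional space of symmetric bilinear forms, and any three are independent. So $\sum\tau_iu_i\otimes u_i=0$ with all $\tau_i\ne0$. This says that $P^\perp=\tau P$, which proves the first assertion.

Consider $I=\{(x,h)\in P\times\TT:x\perp h\}$, mapping to $\TT$ by $h$. This map is an isomorphism away from $P^\perp$ and a trivial $\PP^1$-bundle over $(P^\perp)^\circ$. Thus $m_I=1+qf'$.

The part of $I$ with $x\in P^\circ$ is isomorphic, by $y=hx$, to $P^\circ\times\{\sum y_i=0\}^\circ$. By Lemma \ref{lem:field} its function is $h\mapsto\sum_{x\perp h}f(x)$. Each of the four remaining points of $P$ contributes a plane with three nonzero coefficients, whose function has values in $\{0,1\}$. This gives the inequality. The same argument applies to the transverse line $P^\perp$.
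\end{proof}

\subsection{Decomposition into lines}
For a line $L\subset\PP^3_k$, let $\one_L$ be the indicator function of $L\cap T$. The next lemma is in the spirit of the idempotent theorem of Green--Sanders \cite{GS}, but it has an elementary proof.

\begin{lem}\label{lem:lines}
There are integers $n_L$, indexed by the lines $L\subset\PP^3_k$ such that $L$ and $L^\perp$ both meet $T$, with $\sum n_L^2=O(1)$ and
\[
f=\sum_Ln_L\one_L+r,\qquad f'=\sum_Ln_L\one_{L^\perp}+r',\qquad \|r\|_1+\|r'\|_1=O(1).
\]
\end{lem}

\begin{proof}
Let $L$ be any line meeting $T$, so that $|L\cap T|=q+O(1)$. Put $s_L=\sum_{h\in L^\perp\cap T}f'(h)$. A point outside $L^\perp$ is orthogonal to exactly one point of $L$. So Lemma \ref{lem:incidence} and \eqref{eq:sparse} give
\[
\sum_{x\in L\cap T}|qf(x)-s_L|\le\|f'\|_1+3q=O(q).
\]
Let $n_L$ be the integer nearest to $s_L/q$. Since $f$ is integer-valued,
\begin{equation}\label{eq:online}
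s_L=qn_L+O(1),\qquad\sum_{x\in L\cap T}|f(x)-n_L|=O(1).
\end{equation}
Note that $n_L=0$ if $L^\perp$ misses $T$.

In any collection of at most $q/2$ such lines, each $L$ has at least $q/4$ points at which $f=n_L$ and which lie on none of the others. By \eqref{eq:sparse}, the sum of $n_L^2$ over the collection is $O(1)$. It follows that $\sum n_L^2=O(1)$ over all lines. Define $n'_L$ in the same way, with $f$ and $f'$ exchanged. If $L$ and $L^\perp$ both meet $T$, then \eqref{eq:online} for $f'$ gives $s_L=qn'_{L^\perp}+O(1)$. Hence $n'_{L^\perp}=n_L$.

Now define $r$ and $r'$ by the formulas in the statement. They are integer-valued and satisfy \eqref{eq:sparse}. By \eqref{eq:online}, their restrictions to any line have norm $\|\cdot\|_1=O(1)$. Since $\sum_{h\perp x}\one_{L^\perp}(h)=q\one_L(x)+O(1)$, we still have
\[
qr(x)=\sum_{h\perp x}r'(h)+O(1)\qquad(x\in T).
\]
Let $\Sigma$ be the support of $r$. Two distinct planes meet in a line, which contains $O(1)$ points of $\Sigma$. Therefore
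\[
\frac{q^2}{4}|\Sigma|\le\sum_{x\in\Sigma}\Bigl(\sum_{h\perp x}|r'(h)|\Bigr)^2\le O(1)\|r'\|_1^2+|\Sigma|\,\|r'\|_2^2=O(q^2).
\]
So $|\Sigma|=O(1)$. As $r$ is bounded, $\|r\|_1=O(1)$. The argument for $r'$ is symmetric.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rigidity}}
Say that $L$ \emph{occurs} if $n_L\ne0$. Its Pl\"ucker coordinates $d_{ij}(L)$ satisfy
\begin{equation}\label{eq:plucker}
d_{12}d_{34}-d_{13}d_{24}+d_{14}d_{23}=0.
\end{equation}
For $P$, the three terms of this relation are $\lambda-1$, $1$ and $-\lambda$. Put $d^*_{ij}=e(d_{ij}(P))$.

Let $L$ occur. Since $L$ and $L^\perp$ meet $T$, the four coordinate forms on $L$ are nonzero and no three are proportional. There are thus three possibilities.
\begin{itemize}
\item No $d_{ij}(L)$ vanishes, and $L$ is transverse.
\item Exactly one $d_{ij}(L)$ vanishes. We say that $L$ has \emph{type $ij$}.
\item Exactly two vanish, with complementary indices. Then $L\cap T$ is a coset of some $S_{ij}$, and we call $L$ \emph{toric}.
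\end{itemize}

\smallskip\noindent\emph{Step 1: the sharp bound.}
Let $\phi=\sum n_L\one_L$, summed over the non-toric lines that occur. The Fourier transform of a toric line vanishes at nondegenerate characters. So $|\wh\phi(\chi)|\le2\sqrt q+O(1)$ for these $\chi$.

If $S$ is one of the seven subgroups, each coset of $S$ lies on a toric line or on a line through a coordinate vertex. So it meets a line $L$ appearing in $\phi$ at most once. Parseval's identity on $T/S$ gives $\sum_{\chi|_S=1}|\wh{\one_L}(\chi)|^2\le N^3$. Hence the sum of $|\wh\phi(\chi)|^2$ over the degenerate characters is $O(N^3)$.

Let $w\colon T\to\ZZ$ satisfy $\|w\|_1\le2$. Parseval's identity on $T$ now gives
\[
\|\phi*w\|_2^2\le4q\|w\|_2^2+O(\sqrt q).
\]
Write $\phi*w=\sum c_L\one_L$ as a sum over boundedly many distinct lines. The left side is then $q\sum c_L^2+O(1)$. For large $q$ we conclude that
\begin{equation}\label{eq:sharp}
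\sum_Lc_L^2\le4\|w\|_2^2.
\end{equation}

\smallskip\noindent\emph{Step 2: projections.}
The \emph{$m$-th face} of a vector $(d_{ij})$ is the triple of its entries with $i,j\ne m$, taken up to a scalar. Call it \emph{regular} if all three entries are nonzero. The $m$-th face of a line gives the equation of its image under the projection $\pi_m$ that forgets the $m$-th coordinate. All faces of a transverse line are regular. For a line of type $ij$ exactly the faces $i$ and $j$ are regular, and a toric line has no regular face.

Two regular faces $m$ and $m'$ share a nonzero entry. So they determine all entries except $d_{mm'}$, up to a common scalar. For a line, \eqref{eq:plucker} then determines $d_{mm'}$. Hence \emph{two distinct lines share at most one regular face}.

The projection $\pi_m$ identifies $P^\circ$ with the torus part of a transverse line in $\PP^2$, minus one rational point. By Lemma \ref{lem:field}, $\pi_{m*}f$ differs at just one point from the indicator function of the line given by the $m$-th face of $d^*$. Comparing with Lemma \ref{lem:lines}, we get an identity of formal sums
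\begin{equation}\label{eq:faces}
\sum_L n_L\,[\text{$m$-th face of $L$}]=[\text{$m$-th face of $d^*$}],
\end{equation}
where $L$ runs through the occurring lines whose $m$-th face is regular.

Translation preserves types, while $L\mapsto L^\perp$ exchanges type $ij$ with the complementary type. Since $f'$ is a translate of $f$, Lemma \ref{lem:lines} lets us match the occurring lines of each type with those of the complementary type, preserving coefficients. Define a \emph{block} to be an occurring transverse line or a matched pair. Each block $B$ has a coefficient $n_B$, and it has exactly one regular $m$-th face for every $m$.

By \eqref{eq:faces}, $\sum n_B=1$, so $\sum n_B^2$ is odd. By \eqref{eq:sharp} with $w=\delta_1$, we have $\sum n_B^2\le4$ even when pairs are counted twice. So either there is one block, with coefficient $1$, or there are three blocks $B_0,B_1,B_2$ with coefficients $-1,1,1$, at most one of which is a pair.

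\smallskip\noindent\emph{Step 3: there is only one block.}
Suppose there are three. By \eqref{eq:faces}, at each face $B_0$ agrees with one of $B_1,B_2$, and $d^*$ agrees with the other. Two distinct transverse lines agree at no more than one face, and a transverse line agrees with a pair at no more than two. To account for four faces, $B_0$ must be a pair, and it must agree with $B_1$ and $B_2$ at complementary sets of two faces.

After renumbering the coordinates, $d^*$ agrees with $B_1$ at faces $1,4$ and with $B_2$ at faces $2,3$. Up to scalars, $d(B_1)$ is then obtained from $d^*$ by multiplying $d^*_{14}$ by some $t\in k^\times$, and $d(B_2)$ by multiplying $d^*_{23}$ by some $t'$. Relation \eqref{eq:plucker} gives $t=t'$. Translation by $s\in T$ multiplies $d_{ij}$ by $s_is_j$. So $B_2=sB_1$ for $s=(1:t:t:1)$, and $s\ne1$.

Take $w=\delta_1+\delta_s$. The transverse part of $\phi*w$ is $\one_{B_1}+2\cdot\one_{B_2}+\one_{sB_2}$, which contributes at least $6$ to $\sum c_L^2$. The rest is minus a sum of four non-transverse lines, which contributes at least $4$. This contradicts \eqref{eq:sharp}, whose right side is $8$.

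\smallskip\noindent\emph{Step 4: conclusion.}
If the block is a transverse line, it agrees with $d^*$ at every face, so $d^*$ satisfies \eqref{eq:plucker}. This is the first alternative of the theorem. If the block is a pair, let $L$ be one of its lines, of type $ij$. Then $d(L)$ is $d^*$ with the entry $ij$ replaced by zero. So $d^*$ satisfies \eqref{eq:plucker} with one term omitted, which is the second alternative.

Finally, suppose $|\wh f(\chi)|\le2\sqrt q$ for all $\chi\ne1$. By Fourier inversion, the pushforward of $f$ to any quotient of $T$ of order at least $N$ has values $O(\sqrt q)$. A toric line would produce a value $n_LN+O(1)$ on some $T/S_{ij}$, so no toric line occurs. If the block were a pair, the function $x_i/x_j$ would be constant on its line of type $ij$ and injective on the other line. The pushforward by $x_i/x_j$ would then have a value $q+O(1)$. So the block is a transverse line. \qed

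\section{Proof of the main theorems}\label{s:proofs}

\subsection{Proof of Theorem \ref{thm:affine}}
Let $\Spec R$ be the universal pro-\'etale Galois cover of $X$. It is connected, $\ol\FF_q\subset R$, and $\pi_1(X)$ acts on $R$ with finite orbits. We must show that there is a unique $\ol\FF_q$-algebra homomorphism $\varepsilon\colon R\to\ol\FF_q$ with $\varepsilon(\sigma a)=\varepsilon(a)^q$ for all $a\in R$. Such a homomorphism is precisely a point above $X(\FF_q)$ whose Frobenius element is $\sigma$.

For $u\in R^\times$, choose $n$ with $\sigma^nu=u$ and $y\in R$ with $y^{q^n-1}=u$. Put
\[
e(u)=\sigma^n(y)/y\in\ol\FF_q^\times.
\]
This does not depend on $y$. It does not depend on $n$ either. Indeed, let $Q=q^n$ and $z^{Q^m-1}=u$, and write $\sigma^nz=\zeta z$. Then the definitions using $n$ and $nm$ both give $\zeta^{1+Q+\dots+Q^{m-1}}$. So $e$ is a homomorphism. It is the identity on $\ol\FF_q^\times$, and $e(\sigma u)=e(u)^q$.

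\begin{lem}\label{lem:additive}
If $u$, $v$ and $u-v$ are units of $R$, then $e(u-v)=e(u)-e(v)$.
\end{lem}

\begin{proof}
Put $\lambda=u/v$. Choose $n$ such that $\sigma^n\lambda=\lambda$ and $Q=q^n\ge q_0$. Let $X'\to X$ be the cover defined by the subgroup fixing $\lambda$ and every element of $\FF_Q$. Then $\lambda$ is a morphism from $X'$ to $U=\PP^1_{\FF_Q}\setminus\{0,1,\infty\}$. Lift the image of $\sigma^n$ in $\pi_1(U)$ to an element $\gamma\in\Gal_F$, where $F=\FF_Q(t)$. We apply \S\ref{ss:counting} to $(F,\gamma,Q)$. The resulting homomorphism sends $t$ to $e(\lambda)$ and $t-1$ to $e(\lambda-1)$.

The curves $C_{gP_t}$ extend to smooth projective families over $U$. Pull their Jacobians back to $X'$ and apply Lemma \ref{lem:covers} to $\sigma^n$. The traces of $\gamma$ on their Tate modules are rational and independent of $\ell$, and the eigenvalues are roots of $Q$-Weil polynomials. In particular the traces are integers. By Lemma \ref{lem:integral}, $m_{P_t}$ is integer-valued and $|\wh m_{P_t}(\chi)|\le2\sqrt Q$ for $\chi\ne1$. Also $\wh m_{P_t}(1)=Q-3$. Theorem \ref{thm:rigidity} gives $e(\lambda-1)=e(\lambda)-1$.
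\end{proof}

We now use affineness, through a polynomial of Abhyankar's type. For any $a_1,\dots,a_m\in R$, the monic polynomial
\[
Y\prod_i(Y-a_i)^p-1
\]
has derivative $\prod_i(Y-a_i)^p$, which is invertible modulo the polynomial. So it defines a finite \'etale $R$-algebra and has a root $y\in R$. Then $y$ and all the $y-a_i$ are units. In particular, $R^\times$ generates $R$ additively.

For $a\in R$, choose $y$ such that $y$ and $y-a$ are units, and set
\[
\varepsilon(a)=e(y)-e(y-a).
\]
If $z$ is a second choice and $z-y$ is a unit, Lemma \ref{lem:additive} gives
\[
e(z)-e(y)=e(z-y)=e(z-a)-e(y-a),
\]
so the two choices agree. Any two choices can be compared with a common $z$, so $\varepsilon$ is well defined. Choosing $y$ such that $y$, $y-a$ and $y-a-b$ are units shows that $\varepsilon(a+b)=\varepsilon(a)+\varepsilon(b)$. By Lemma \ref{lem:additive}, $\varepsilon$ extends $e$. Since the units generate $R$ additively, $\varepsilon$ is an $\ol\FF_q$-algebra homomorphism with $\varepsilon(\sigma a)=\varepsilon(a)^q$.

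For uniqueness, let $\varepsilon'$ be any such homomorphism. With $u$, $n$ and $y$ as in the definition of $e$, apply $\varepsilon'$ to $\sigma^ny=e(u)y$. We get $e(u)=\varepsilon'(y)^{q^n-1}=\varepsilon'(u)$. Hence $\varepsilon'=\varepsilon$. \qed

\subsection{Construction of a valuation}
For global fields both alternatives of Theorem \ref{thm:rigidity} occur, and the second one detects zeros and poles. The following lemma resembles the construction of valuations from rigid elements \cite{AEJ}. We prove it directly.

\begin{lem}\label{lem:valuation}
Let $E$ be a field, let $k$ be a finite field, and let $e\colon E^\times\to k^\times$ be a homomorphism with $e(-1)=-1$. Suppose that $e$ restricts to an isomorphism on some subgroup $M\subset E^\times$, and that
\begin{equation}\label{eq:three}
e(x+y)\in\{e(x),\ e(y),\ e(x)+e(y)\}\quad\text{whenever }e(x)\ne\pm e(y).
\end{equation}
If $|k|$ exceeds an absolute constant, then $E$ has a valuation whose residue field has $|k|$ elements.
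\end{lem}

\begin{proof}
Put $N=|M|$. Call a pair or triple in $E^\times$ \emph{independent} if the subset sums of its $e$-values, including the empty sum, are distinct. For a pair this means $e(x)\ne\pm e(y)$. Given an independent pair $(x,y)$ and any $z\in E^\times$, the triple $(x,y,\zeta z)$ is independent for all but at most eight $\zeta\in M$.

For an independent pair, write $x\succ y$, $y\succ x$ or $x\sim y$ in the three respective cases of \eqref{eq:three}. These relations are invariant under multiplication. For an independent triple, two applications of \eqref{eq:three} show that $e(x+y+z)$ is the sum of the $e$-values over a unique nonempty subset $I\subset\{x,y,z\}$. Adding $x$ and $y$ first shows that $I\cap\{x,y\}$, if nonempty, equals $\{x\}$, $\{y\}$ or $\{x,y\}$ according as $x\succ y$, $y\succ x$ or $x\sim y$. The same holds for the other two pairs. Thus the members of $I$ are equivalent to each other and dominate the remaining elements. In particular, $\succsim$ is a total preorder on the triple, with $I$ as its set of maximal elements.

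We claim that every independent pair in $M$ satisfies $x\sim y$. Let
\[
D=\{\alpha\in M:\alpha\succ1\},\qquad D'=\{\alpha\in M:\alpha\succsim1\}.
\]
Then $|D|\le N/2$ and $|D'|\ge N/2-1$. Suppose $D$ is nonempty. For $\alpha\in D$, transitivity on $(1,\alpha,\alpha\beta)$ gives $\alpha\beta\in D$ for all but $O(1)$ elements $\beta\in D'$. So $|D|=N/2+O(1)$, and $|\alpha D\setminus D|=O(1)$ for all $\alpha\in D\cup D^{-1}$. This union omits only $O(1)$ elements of $M$. Therefore
\[
|D|(N-|D|)=\sum_{\alpha\in M}|\alpha D\setminus D|=O(N),
\]
which is false for large $N$. This proves the claim.

Now let $(x,y)$ and $(\zeta x,y)$ be independent, with $\zeta\in M$. Choose $\xi\in M$ such that $(x,y,\xi x)$ and $(\zeta x,y,\xi x)$ are independent. Since $x\sim\xi x\sim\zeta x$, the two pairs satisfy the same relation. So the relation depends only on cosets of $M$. Any three cosets have independent representatives, so we obtain an invariant total preorder on $E^\times/M$. Let $|\cdot|$ be the resulting homomorphism from $E^\times$ onto a totally ordered abelian group, and put $|0|=0$.

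If $(x,y)$ is independent and $|y|\le|x|$, then $|x+y|=|x|$. Indeed, choose $\xi\in M$ with $(x,y,\xi x)$ independent. The description of $I$ gives $e(x+y+\xi x)=e(x+y)+e(\xi x)$, so $x+y\sim\xi x$.

Next we show that
\begin{equation}\label{eq:oneunits}
|a|<1\quad\Longrightarrow\quad|1+a|=1\ \text{ and }\ e(1+a)=1.
\end{equation}
We may assume $a\ne0$. If $e(a)\ne\pm1$, this follows from the previous paragraph. Otherwise choose $\zeta\in M$ such that neither $e(\zeta)$ nor $1-e(\zeta)$ is $\pm1$. Then $|1-\zeta|=1$ and $e(1-\zeta)=1-e(\zeta)$. The case already treated applies in turn to both factors of
\[
1+a=(1+\zeta a)\Bigl(1+\frac{(1-\zeta)a}{1+\zeta a}\Bigr).
\]
This proves \eqref{eq:oneunits}. If $|x|\le1<|1+x|$, then \eqref{eq:oneunits} applied to $x=(1+x)(1-(1+x)^{-1})$ gives a contradiction. So $|\cdot|$ is a valuation.

Let $\kappa$ be its residue field. By \eqref{eq:oneunits}, $e$ induces a surjection $\bar e\colon\kappa^\times\to k^\times$. It is additive on pairs with $\bar e(x)\ne\pm\bar e(y)$. Suppose $\bar e(1+d)=1$ with $d\ne0$. Choose $z\in\kappa^\times$ with $\bar e(z)\ne\pm1$ and $1+\bar e(z)\ne\pm\bar e(d)$. Then
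\[
1+\bar e(z)=\bar e\bigl((1+d)+z\bigr)=\bar e\bigl((1+z)+d\bigr)=1+\bar e(z)+\bar e(d),
\]
which is impossible. So $\bar e$ is bijective.
\end{proof}

\subsection{Proof of Theorem \ref{thm:global}}
The implication (1)$\Rightarrow$(2) is due to Grothendieck \cite[Expos\'e IX, \S4]{SGA7}. For $\sigma$ as in (1), the characteristic polynomial on $V_\ell A$ is integral and independent of $\ell$, and its roots have absolute value $1$, $\sqrt q$ or $q$. Only $\sqrt q$ occurs when the reduction is potentially good.

Assume (2). Applying it to an elliptic curve with $j$-invariant $0$ and taking determinants, we see that $\sigma$ acts on the roots of unity of order prime to $p$ by the power $\pm q$. Choose a large even integer $n$, and put $\gamma=\sigma^n$ and $Q=q^n$. Let $E\subset K^s$ be the fixed field of $\gamma$. It contains the group $M$ of $(Q-1)$-th roots of unity.

We apply \S\ref{ss:counting} to $(F,\gamma,Q)$, for the finite extensions $F$ of $K(M)$ inside $E$. By Lemma \ref{lem:covers}, for every abelian variety over $F$ the trace of $\gamma$ is an integer independent of $\ell$, and the eigenvalues have absolute value at most $Q$. They have absolute value $\sqrt Q$ if the reduction is potentially good at all places of residue characteristic $p$, since Weil restriction preserves this property. Lemmas \ref{lem:integral} and \ref{lem:field} give a field $k$ with $Q$ elements and a homomorphism $e\colon E^\times\to k^\times$. For $\lambda\in F\setminus\{0,1\}$, Lemma \ref{lem:integral} also shows that $m_{P_\lambda}$ is integer-valued, with Fourier coefficients bounded by $2Q$.

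It remains to check the bound $2\sqrt Q$ at nondegenerate characters. These characters define an idempotent in $\QQ[T]$, and hence an abelian subvariety $J$ of $\Jac C_{P_\lambda}$. By Lemma \ref{lem:integral}(2), it suffices to show that $J$ has potentially good reduction at each place of residue characteristic $p$.

Since $p\nmid|T|$, after a finite extension the cover $C_{P_\lambda}\to P_\lambda$ extends to an admissible cover of the stable model of the four-pointed line $P_\lambda$ (see \cite{ACV}). If that model is smooth, so is the cover. Otherwise its special fiber has one node, separating two marked points $i,j$ from the other two. On the corresponding annulus, with parameter $z$, the coordinates can be scaled so that $x_i/z$, $x_j/z$ and the other two coordinates are units. So the nodes of the cover form a single $T$-orbit with stabilizer $S_{ij}$, which preserves the two branches. Only degenerate characters therefore occur in the first cohomology of the dual graph. Hence the semistable reduction of $J$ has toric rank zero, as required.

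Theorem \ref{thm:rigidity} now applies to every $\lambda\in E\setminus\{0,1\}$. Any three nonzero elements of $E$ with sum zero are proportional to some $(\lambda-1,1,-\lambda)$, so \eqref{eq:three} holds. By Lemma \ref{lem:valuation}, $E$ has a valuation with residue field $\FF_Q$. It is nontrivial because $E$ is infinite.

The extension $E_m$ of $E$ generated by the $(Q^m-1)$-th roots of unity has degree $m$. Since $\Gal(K^s/E)$ is procyclic, $K^s=\bigcup_mE_m$. Any extension of the valuation to $E_m$ has residue degree at least $m$, so it is unique. We obtain a place $w$ of $K^s$ fixed by $\gamma$, and $\gamma$ acts on its residue field $\ol\FF_p$ by $x\mapsto x^Q$.

The element $\gamma$ also fixes $\sigma w$. By F.~K.~Schmidt's theorem, the decomposition groups of distinct places of $K^s$ intersect trivially \cite[Corollary 12.1.3]{NSW}. So $\sigma w=w$. Finally, $\Gal(\ol\FF_p/\FF_p)$ is abelian and torsion-free, so $\sigma$ acts on the residue field by $x\mapsto x^q$. \qed

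\end{document}
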